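\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=26mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
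\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\hH}{\widehat H}
\newcommand{\hA}{\widehat A}
\newcommand{\fH}{\mathsf H}

\title[Eigenstate Thermalisation with a single impurity]{Eigenstate Thermalisation for a spin chain\\ with a single random impurity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the strong Eigenstate Thermalisation Hypothesis, at every non-zero temperature, for a time independent many-body Hamiltonian with nearest neighbour interactions. The model is a chain of $L$ free fermions, such as the XX chain, whose first site is weakly coupled to a random matrix impurity of only $\cO(\log L)$ qubits. For any deterministic observable, all diagonal matrix elements in the energy eigenbasis are polynomially close to the microcanonical value, and all off-diagonal ones are polynomially small. In particular, every eigenstate of non-extremal energy density is locally a Fermi--Dirac state. The main ingredient is a resolvent bound under complex perturbations by a centred observable, far beyond the range of the Neumann series.
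\end{abstract}

\maketitle

\section{Introduction}

The \emph{Eigenstate Thermalisation Hypothesis (ETH)} of Deutsch \cite{Deutsch} and Srednicki \cite{Srednicki} is the standard explanation of why an isolated many-body system reaches equilibrium. It predicts that the eigenvectors $\bm u_i$ of the Hamiltonian, with energies $E_i$, satisfy
\begin{equation}\label{eq:eth}
 \langle \bm u_i,A\bm u_j\rangle\approx\delta_{ij}\langle A\rangle_{E_i},
\end{equation}
where $\langle A\rangle_E$ is the microcanonical average of the observable $A$ at energy $E$. For \emph{most} eigenvectors and local observables, the diagonal part of \eqref{eq:eth} holds in great generality, even for integrable systems that do not thermalise \cite{BKL,Mori}. The statement that implies thermalisation is the \emph{strong} ETH, which concerns \emph{every} eigenvector.

For random matrices the strong ETH is well understood. Cipolloni, Erd\H os and Schr\"oder \cite{CES} proved it for Wigner matrices. Cipolloni, Erd\H os and Henheik \cite{CEH} obtained the optimal error for all observables and in the entire spectrum. Recent works treat deformations $H_0+\lambda W$ \cite{CEH2} and singularities of the density of states \cite{EHR}. In these models the randomness acts on the whole Hilbert space. Read as systems of $L$ spins, they have exponentially many random couplings, most of which involve a positive fraction of the spins. The randomness is also global in the results of \cite{SHRE} on translation invariant spin systems and of \cite{Roos} on perturbed free fermions. For periodically driven systems, Tsuji \cite{Tsuji} constructed local Clifford circuits that obey the strong ETH at infinite temperature. The original question, however, concerns a time independent Hamiltonian with local interactions, where the right hand side of \eqref{eq:eth} depends on the temperature. We know of no earlier proof of the strong ETH in this setting; see \cite{Huveneers} for a recent discussion.

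In this paper we give such a proof for a model that goes back to Planck \cite{Planck}. He argued that a speck of carbon, however small, brings the radiation in a perfectly reflecting cavity to equilibrium. We replace the radiation by free fermions on $L$ sites and the speck by an $N$-level system described by random matrices:
\begin{equation}\label{eq:H}
 H=H_0\otimes I+2\,I\otimes W_0+\lambda\,V\otimes W_1 .
\end{equation}
Here $H_0$ is, for example, the XX chain, $V$ flips its first spin, and $W_0,W_1$ are independent $N\times N$ GUE matrices. At $\lambda=0$ the strong ETH fails, since the occupation number of each mode is conserved. Our main result, Theorem~\ref{thm:ETH}, states that it holds as soon as
\[
 N^{-1/18}\le\lambda\le L^{-C_0}
\]
for a constant $C_0$. Thus $N$ can be a power of $L$: an impurity of $\cO(\log L)$ qubits thermalises all eigenstates of a system of $L$ qubits. The impurity is not a heat bath, because its energy is bounded while that of the chain is extensive. The temperature is set by the chain itself. There is numerical evidence that a single impurity can restore the ETH in an integrable chain \cite{Santos,Brenes}, and small random matrix inclusions are also the starting point of the avalanche theory of \cite{DRH}.

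We stress what is not proved. The impurity grows with $L$, although only logarithmically, and its coupling tends to zero polynomially. The chain is quadratic, and our error is a power of $L^{-1}$ rather than the expected exponentially small one. The strong ETH for generic translation invariant chains with bounded local dimension remains open.

The proofs for Wigner matrices control resolvents down to the level spacing. Here that spacing is exponentially small in $L$, while there are only polynomially many random parameters. We instead show that \emph{all} vectors whose energy width is polynomially small are thermal. This can be expressed as an operator inequality of degree two in $W_0,W_1$. By the strong convergence theorem of Chen, Garza-Vargas and van Handel \cite{CGV}, which allows matrix coefficients of exponentially large dimension, it suffices to prove the inequality for free semicircular variables. Strong convergence originates in \cite{HT}, and it was recently applied to quantum mixing on graphs in \cite{BLS}.

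The main work is in the free model. We show that its resolvent at distance $\lambda^2\eta$ from the real axis stays bounded when the Hamiltonian is perturbed by $\lambda^2\zeta A$, where $A$ is centred and $\zeta$ is complex with $|\zeta|\gg\eta$. This plays the role of the gain from traceless observables in the multi-resolvent local laws of \cite{CES,CEH}. A Schwarz lemma in $\zeta$ then gives \eqref{eq:eth}; this step is inspired by the use of complex interpolation in \cite{SBT}. For the resolvent bound we combine a factorisation in Fock space, as in Lehner's work \cite{Lehner}, with the Poisson equation of a weak coupling generator of Davies type \cite{Davies}. Weak coupling limits for a fixed small system in a large random matrix reservoir were studied in \cite{LP}; in our setting the sizes are reversed. Finally, Chen and Brand\~ao \cite{CB} derived fast mixing from the ETH, whereas our argument runs in the opposite direction.

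\subsection*{Notations}
The letters $c,C$ denote positive constants that may change from line to line and depend only on the parameters $p$ and $\theta$ introduced below. We write $X\lesssim Y$ for $X\le CY$, and $\cO(Y)$ for a number or an operator of norm $\lesssim Y$. We always assume that $L$ is large and that $\lambda\le L^{-C_0}$. The constant $C_0$ is chosen last, so that each of the finitely many factors $L^C$ in the proofs is smaller than $\lambda^{-1/100}$. For an operator $X$ we set $\Im X=(X-X^*)/2\ii$, and $\{X,Y\}=XY+YX$. Tensor products with the identity are suppressed. For $n\in\{0,1\}^L$, the configuration $n^k$ is obtained by flipping the $k$-th entry.

\section{Main results}

Let $\cF$ be the fermionic Fock space over $L$ modes, with occupation basis $|n\rangle$, $n\in\{0,1\}^L$. The annihilation operators $c_k$ are real matrices in this basis. We consider
\[
 H_0=\sum_{k=1}^L\epsilon_k\,c_k^*c_k,\qquad V=\sum_{k=1}^Lv_k(c_k+c_k^*),\qquad v_k\in\R,\quad \sum_kv_k^2=1 .
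\]
Then $V^2=1$, and $H_0|n\rangle=\cE(n)|n\rangle$ with $\cE(n)=\sum_k\epsilon_kn_k$. We assume that the modes are distinct and that each of them sees the impurity.

\begin{assumption}\label{ass}
We have $0=:\epsilon_0<\epsilon_1<\dots<\epsilon_L\le1$, and for some fixed $p>0$ and all $1\le k\le L$,
\[
 \epsilon_k-\epsilon_{k-1}\ge L^{-p},\qquad v_k^2\ge L^{-p}.
\]
\end{assumption}

\begin{example}[XX chain]\label{ex:XX}
On $(\C^2)^{\otimes L}$ let
\[
 H_0=\frac12\sum_{y=1}^L\sigma_y^+\sigma_y^--\frac14\sum_{y=1}^{L-1}\big(\sigma_y^+\sigma_{y+1}^-+\sigma_y^-\sigma_{y+1}^+\big),\qquad V=\sigma_1^++\sigma_1^- .
\]
Let $a_y$ be the Jordan--Wigner fermions, $\phi_k(y)=\sqrt{2/(L+1)}\,\sin\frac{\pi ky}{L+1}$ and $c_k=\sum_y\phi_k(y)a_y$. Then $\epsilon_k=\frac12-\frac12\cos\frac{\pi k}{L+1}$ and $v_k=\phi_k(1)$, so Assumption~\ref{ass} holds with $p=4$. With the impurity as site $0$, the operator \eqref{eq:H} is a nearest neighbour Hamiltonian.
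\end{example}

The GUE matrices in \eqref{eq:H} have entries of variance $1/N$. The limiting density of states of $2W_0$ is therefore
\[
 \rho(x):=\frac1{8\pi}\sqrt{[16-x^2]_+}\,.
\]
We fix $\theta\in(0,1/2)$ and consider energies in the interval
\[
 I:=\Big[\theta L,\ \sum_k\epsilon_k-\theta L\Big].
\]
Since $\theta$ is arbitrary, this covers all non-zero temperatures, positive, infinite and negative. For $E\in I$ we define the microcanonical average
\begin{equation}\label{eq:micro}
 \langle A\rangle_E:=\frac{\Tr\,[\rho(H_0-E)A]}{\Tr\,\rho(H_0-E)} .
\end{equation}
The weight $\rho(H_0-E)$ counts the impurity states that bring the total energy to $E$.

\begin{theorem}[Eigenstate Thermalisation Hypothesis]\label{thm:ETH}
There are constants $C_0,L_0$, depending only on $p$ and $\theta$, such that the following holds under Assumption~\ref{ass} whenever
\begin{equation}\label{eq:regime}
 L\ge L_0,\qquad N^{-1/18}\le\lambda\le L^{-C_0}.
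\end{equation}
Almost surely $H$ has simple spectrum. Let $\bm u_i$ be its normalised eigenvectors, with eigenvalues $E_i$. For every deterministic operator $A$ on $\cF\otimes\C^N$ with $\|A\|\le1$, with probability at least $1-\exp(-N^{1/10})$,
\begin{equation}\label{eq:main}
 \max_{i,j:\ E_i,E_j\in I}\big|\langle\bm u_i,A\bm u_j\rangle-\delta_{ij}\langle A\rangle_{E_i}\big|\le\lambda^{1/20}.
\end{equation}
\end{theorem}

The observable need not be local. The probability bound also allows a union bound over all $4^L$ Pauli strings. For observables of the chain we prove more: approximate eigenvectors are thermal as well.

\begin{theorem}[Approximate eigenvectors]\label{thm:quasi}
Under the assumptions of Theorem~\ref{thm:ETH}, let $A$ be a deterministic operator on $\cF$ with $\|A\|\le1$. With probability at least $1-\exp(-2N^{1/10})$, the bound
\[
 \big|\langle\psi_+,A\psi_-\rangle-\langle A\rangle_{E_+}\langle\psi_+,\psi_-\rangle\big|\le\lambda^{1/16}
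\]
holds for all $E_\pm\in I$ and all unit vectors $\psi_\pm$ with $\|(H-E_\pm)\psi_\pm\|\le\lambda^4$.
\end{theorem}

For $E\in I$, define the inverse temperature $\beta=\beta(E)$ by $\sum_k\epsilon_k(1+\ee^{\beta\epsilon_k})^{-1}=E$. The following consequences are proved in Appendix~\ref{app}.

\begin{corollary}[Every eigenstate is locally Fermi--Dirac]\label{cor:FD}
Consider Example~\ref{ex:XX} in the regime \eqref{eq:regime} and fix $q\in\mathbb N$. With probability at least $1-\ee^{-L}$, for all $i$ with $E_i\in I$ and all intervals $X$ of $q$ spins,
\[
 \Big\|\Tr_{X^c}|\bm u_i\rangle\langle\bm u_i|-\frac{\Tr_{X^c}\,\ee^{-\beta(E_i)H_0}}{\Tr\,\ee^{-\beta(E_i)H_0}}\Big\|_1\le C_q\sqrt{\frac{\log L}{L}} .
\]
\end{corollary}

\begin{corollary}[Thermalisation of all initial states]\label{cor:time}
On the event of Theorem~\ref{thm:quasi}, for all $T\ge\lambda^{-5}$ and all unit vectors $\psi$ in the range of $\bm 1_I(H)$,
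\[
 \Big|\frac1T\int_0^T\langle\psi,\ee^{\ii tH}A\ee^{-\ii tH}\psi\rangle\,\dd t-\sum_{i:\,E_i\in I}|\langle\bm u_i,\psi\rangle|^2\langle A\rangle_{E_i}\Big|\le\lambda^{1/20}.
\]
\end{corollary}

\begin{remark}
(i) By Theorem~\ref{thm:quasi}, the bound \eqref{eq:main} for observables of the chain also holds for every self-adjoint $H'$ with $\|H'-H\|\le\lambda^4$, even one that depends on $W_0,W_1$. The radius $\lambda^4$ may be polynomial in $L$, far above the level spacing.

(ii) It is necessary that $A$ does not depend on $H$. The restriction of $\bm u_i$ to the chain has rank at most $N$. For polynomial $N$, the projection onto its range has expectation one in $\bm u_i$ and an exponentially small microcanonical average.

(iii) Unlike for a single GUE matrix, invariance does not explain the result. The law of $H$ is invariant under unitaries acting on the impurity, and these leave every observable of the chain unchanged.
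\end{remark}

\subsection{The free model}
Let $\mathcal K$ be the full Fock space over $\C^2$, with left creation operators $\ell_0,\ell_1$. They satisfy $\ell_a^*\ell_b=\delta_{ab}$, and $s_a=\ell_a+\ell_a^*$, $a=0,1$, are free semicircular variables. We write $\ell=\ell_1$. For every continuous matrix valued function $F$,
\begin{equation}\label{eq:ell}
 \ell^*F(2s_0)\ell=\int F(s)\rho(s)\,\dd s .
\end{equation}
Indeed, since $\ell_0^*\ell=0$, normal ordering shows that $\ell^*s_0^k\ell$ is the vacuum expectation of $s_0^k$.

To treat two energies $E_\pm\in I$ at once, we double the space. On $\widehat\cF=\cF\oplus\cF$ set
\[
 \hH_0:=\begin{pmatrix}H_0-E_+&0\\0&H_0-E_-\end{pmatrix},\qquad
 \hA:=\begin{pmatrix}0&\mathring A\\ \mathring A^*&0\end{pmatrix},\qquad \mathring A:=A-\langle A\rangle_{E_+},
\]
and let $V$ and $c_k$ act diagonally. The free Hamiltonian on $\widehat\cF\otimes\mathcal K$ is
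\[
 \fH:=\hH_0+2s_0+\lambda Vs_1 .
\]
Our main technical result is deterministic.

\begin{theorem}[Thermalisation in the free model]\label{thm:free}
Let $L\ge L_0$, $\lambda\le L^{-C_0}$, $E_\pm\in I$, and let $A$ act on $\cF$ with $\|A\|\le1$. Then every unit vector $\psi\in\widehat\cF\otimes\mathcal K$ satisfies
\[
 \langle\psi,\hA\psi\rangle\le\lambda^{1/15}+\lambda^{-5/2}\|\fH\psi\| .
\]
\end{theorem}

\subsection{Proof of Theorems \ref{thm:ETH} and \ref{thm:quasi}}
We use the following result \cite[Theorem 1.1]{CGV}. There is an absolute constant $c_*>0$ such that, for $\varepsilon\in(0,1]$ and every noncommutative polynomial $P$ of degree two in two variables, with matrix coefficients of dimension at most $\ee^{c_*N\varepsilon^2}$,
\begin{equation}\label{eq:CGV}
 \Prob\big[\|P(W_0,W_1)\|\ge(1+\varepsilon)\|P(s_0,s_1)\|\big]\le\frac N{c_*\varepsilon}\,\ee^{-c_*N\varepsilon^2}.
\end{equation}

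\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Fix $E_\pm$. Since $\lambda^{-5/2}y\le\lambda+\lambda^{-6}y^2$, Theorem~\ref{thm:free} gives $\hA-\lambda^{-6}\fH^2\le2\lambda^{1/15}$. Moreover $\|\fH\|\le L+6$. Hence
\[
 P(s_0,s_1):=\lambda^{-7}+\hA-\lambda^{-6}\fH^2\qquad\text{satisfies}\qquad 0\le P(s_0,s_1)\le\lambda^{-7}+2\lambda^{1/15}.
\]
We apply \eqref{eq:CGV} with $\varepsilon=\lambda^8$. This is allowed, because the coefficients have dimension $2^{L+1}$ and $N\varepsilon^2\ge N^{1/9}\ge L^{2C_0}$. Outside an event of probability $N^2\exp(-c_*N^{1/9})$, we obtain
\begin{equation}\label{eq:finiteN}
 \hA\le4\lambda^{1/15}+\lambda^{-6}\big[(H-E_+)^2\oplus(H-E_-)^2\big].
\end{equation}
By a union bound, \eqref{eq:finiteN} holds with the required probability for all $E_\pm$ in a $\lambda^4$-net of $I$.

Now let $E_\pm,\psi_\pm$ be as in the theorem, and move $E_\pm$ to the nearest points of the net. Then $\|(H-E_\pm)\psi_\pm\|\le2\lambda^4$. By Proposition~\ref{prop:shell}(b) below, $\langle A\rangle_{E_+}$ changes by at most $\lambda$. Testing \eqref{eq:finiteN} against $(\psi_+,\ee^{\ii\varphi}\psi_-)/\sqrt2$ and optimising over $\varphi$ gives $|\langle\psi_+,\mathring A\psi_-\rangle|\le5\lambda^{1/15}$. This proves the theorem.
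\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ETH}]
Simplicity of the spectrum is checked in Appendix~\ref{app:simple}. Let $A'$ be the normalised partial trace of $A$ over the impurity. Then $\|A'\|\le1$ and $\langle A'\rangle_E=\langle A\rangle_E$, and Theorem~\ref{thm:quasi} applies to $A'$.

Let $U$ be an independent Haar unitary acting on the impurity. The operator $UHU^*$ has the same law as $H$, and its eigenvectors are $U\bm u_i$. Given $H$, the function $U\mapsto\langle U\bm u_i,AU\bm u_j\rangle$ is $2$-Lipschitz for the Hilbert--Schmidt norm and has mean $\langle\bm u_i,A'\bm u_j\rangle$. By concentration on the unitary group \cite[Theorem 5.17]{Meckes}, it deviates from this mean by more than $\lambda^{1/16}$ with probability at most $4\exp(-cN\lambda^{1/8})\le4\exp(-cN^{1/2})$. A union bound over the $4^LN^2$ pairs $(i,j)$ yields \eqref{eq:main} for $UHU^*$, and hence for $H$.
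\end{proof}

It remains to prove Theorem~\ref{thm:free}.

\section{The free model: Proof of Theorem \ref{thm:free}}\label{sec:free}

The proof has three steps, followed by a short argument from complex analysis.
\begin{itemize}
\item[\bf 1.] \textbf{Mixing in an energy shell.} The golden rule transitions induced by the impurity define a Markov chain on occupation numbers. It has a polynomial spectral gap (Proposition~\ref{prop:shell}).
\item[\bf 2.] \textbf{Poisson equation.} The corresponding quantum generator can be approximately inverted, in operator norm, on centred observables (Proposition~\ref{prop:poisson}).
\item[\bf 3.] \textbf{Resolvent bound.} The solution provides a Lyapunov function, which controls the resolvent under complex perturbations (Proposition~\ref{prop:res}).
\end{itemize}

For the first step fix $E\in I$ and set
\[
 x(n):=\cE(n)-E,\qquad w(n):=\pi\rho(x(n)),\qquad \mathcal Z:=\sum_nw(n),\qquad \nu_E(n):=\frac{w(n)}{\mathcal Z}.
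\]
Thus $\langle A\rangle_E=\sum_n\nu_E(n)\langle n|A|n\rangle$. The Markov chain jumps from $n$ to $n^k$ at rate $v_k^2w(n^k)$, and it is reversible with respect to $\nu_E$. For $b\in\R$, let $\mu_b$ be the product measure proportional to $\ee^{-b\cE(n)}$.

\begin{proposition}[Step 1: Mixing in an energy shell]\label{prop:shell}
Uniformly in $E\in I$ the following holds.
\begin{itemize}
\item[(a)] If $|x(n)|\le4+\theta/4$, then $\sum_kv_k^2w(n^k)\ge L^{-C}$.
\item[(b)] If $E'\in I$ and $|E-E'|\le1$, then $\sum_n|\nu_E(n)-\nu_{E'}(n)|\le L^C|E-E'|^{1/2}$.
\item[(c)] We have $|\beta(E)|\le1/\theta$ and $\nu_E\lesssim\sqrt L\,\mu_{\beta(E)}$.
\item[(d)] Every function $f$ satisfies $\mathrm{Var}_{\nu_E}(f)\le L^C\,\mathcal D(f)$, where
\[
 \mathcal D(f):=\frac12\sum_{n,k}\nu_E(n)\,v_k^2\,w(n^k)\,|f(n^k)-f(n)|^2 .
\]
\end{itemize}
\end{proposition}

For the other two steps we fix $E_\pm\in I$ and the parameters
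\begin{equation}\label{eq:par}
 \delta:=\lambda^{1/2},\qquad\eta:=\lambda^{1/5},\qquad r:=\lambda^{1/8}.
\end{equation}
The basis of $\widehat\cF$ is labelled by pairs $(n,\pm)$, and $\hH_0$ is diagonal with entries $x_\pm(n)=\cE(n)-E_\pm$. The two parts of any other diagonal matrix are likewise denoted by a subscript $\pm$.

The Fourier transform $\widehat\rho(t)=\int\ee^{-\ii ts}\rho(s)\,\dd s$ satisfies $|\widehat\rho(t)|\lesssim(1+t)^{-3/2}$ for $t\ge0$. Hence
\begin{equation}\label{eq:holder}
 \int_0^\infty|\widehat\rho(t)|\min\{1,ty\}\,\dd t\lesssim\sqrt y,\qquad y\ge0 .
\end{equation}
In particular, the function
\[
 m(x):=\ii\int_0^\infty\widehat\rho(t)\,\ee^{-\ii tx}\,\dd t=\int\frac{\rho(s)\,\dd s}{x+s-\ii0}
\]
is bounded and $1/2$-H\"older continuous on $\R$, with $\Im m=\pi\rho$. We define the diagonal matrices
\[
 M_0:=m(\hH_0),\qquad w:=\Im M_0,\qquad Q:=\bm1\big(|\hH_0|>4+\delta\big).
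\]

Next, write $V=\sum_jV_j$, where $j$ runs over $\pm1,\dots,\pm L$, with $V_k=v_kc_k^*$ and $V_{-k}=v_kc_k$. Then
\begin{equation}\label{eq:freq}
 [\hH_0,V_j]=\omega_jV_j,\qquad\omega_{\pm k}=\pm\epsilon_k,\qquad|\omega_i-\omega_j|\ge L^{-p}\quad(i\ne j).
\end{equation}
The map $\cS(Z):=\sum_jV_j^*ZV_j$ is unital and completely positive. It sends a diagonal matrix $f(n)$ to the diagonal matrix $\sum_kv_k^2f(n^k)$. We write
\[
 \cS(M_0)=\Lambda+\ii\Gamma,\qquad\Gamma=\cS(w),
\]
with $\Lambda$ and $\Gamma$ real and diagonal. By Proposition~\ref{prop:shell}(a),
\begin{equation}\label{eq:damp}
 \Gamma+Q\ge L^{-C}.
\end{equation}
The weak coupling generator is
\begin{equation}\label{eq:L}
 \cL(Y):=\frac\ii2\big[\lambda^{-2}\hH_0-\Lambda,\,Y\big]+\cS\big(\sqrt w\,Y\sqrt w\big)-\frac12\{\Gamma+Q,\,Y\}.
\end{equation}

We call a self-adjoint matrix $B$ on $\widehat\cF$ \emph{admissible} if $\|B\|\lesssim1$, its two diagonal blocks vanish, and its entries $B(n,n'):=\langle n,+|B|n',-\rangle$ satisfy
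\begin{equation}\label{eq:adm}
 B(n,n')=0\quad\text{if }|x_+(n)-x_-(n')|>\delta,\qquad\sum_n\nu_{E_+}(n)B(n,n)=0 .
\end{equation}

\begin{proposition}[Step 2: Poisson equation]\label{prop:poisson}
For every admissible $B$ there is a self-adjoint matrix $Y_1$ with
\[
 \|Y_1\|\le L^C,\qquad\|\cL(Y_1)+B\|\le L^C\lambda^{1/4},\qquad\|[\hH_0,Y_1]\|\le L^C\lambda^2 .
\]
\end{proposition}

\begin{proposition}[Step 3: Resolvent bound]\label{prop:res}
For every admissible $B$ and every $\zeta\in\C$ with $|\zeta|\le r$, the operator
\[
 \fH(\zeta):=\fH-\ii\lambda^2(\eta+Q)+\lambda^2\zeta B
\]
is invertible, and $\|\fH(\zeta)^{-1}\|\le\lambda^{-3}$.
\end{proposition}

A Neumann series would only cover $|\zeta|\lesssim\eta$. The ratio $\eta/r\ll1$ is the source of the small error in Theorem~\ref{thm:free}.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We first remove the high frequencies of $\hA$. Fix an even, real $\chi\in C_c^\infty((-1,1))$ that equals one near the origin. Define $B$ by multiplying each entry of $\hA$ by $\chi(\omega/\delta)$, where $\omega$ is the difference of the two corresponding eigenvalues of $\hH_0$. Then $\hA-B=[\hH_0,A_1]$, where $A_1$ is obtained in the same way with the multiplier $(1-\chi(\omega/\delta))/\omega$.

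The functions $\chi(\omega)$ and $(1-\chi(\omega))/\omega$ belong to $H^1(\R)$, so their Fourier transforms are integrable. Writing $B$ and $A_1$ as integrals of $\ee^{\ii t\hH_0}\hA\ee^{-\ii t\hH_0}$, we get $\|B\|\lesssim1$ and $\|A_1\|\lesssim1/\delta$. Since $B(n,n)$ is a constant multiple of $\langle n|\mathring A|n\rangle$, the matrix $B$ is admissible. Moreover $[\hH_0,A_1]=[\fH-\lambda Vs_1,A_1]$, and hence
\begin{equation}\label{eq:high}
 |\langle\psi,(\hA-B)\psi\rangle|\lesssim\delta^{-1}\big(\|\fH\psi\|+\lambda\big).
\end{equation}

Now consider
\[
 f(\zeta):=-\ii\lambda^2\eta\,\langle\psi,\fH(\zeta)^{-1}\psi\rangle .
\]
By Proposition~\ref{prop:res}, $f$ is holomorphic and bounded by $1/\lambda$ on the disc $|\zeta|\le r$. For real $\zeta$ we have $\Im\fH(\zeta)\le-\lambda^2\eta$, so $|f(\zeta)|\le1$. In the upper half disc, the harmonic measure of the semicircle seen from $\ii y$ is $\frac4\pi\arctan(y/r)$. Since $\log|f|$ is subharmonic, with $\tau:=\lambda^{1/10}$ we obtain
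\begin{equation}\label{eq:upper}
 |f(\ii\tau\eta)|\le\exp\Big(\frac{4\tau\eta}{\pi r}\log\frac1\lambda\Big)\le1+C\tau\,\frac\eta r\log\frac1\lambda .
\end{equation}

On the other hand, $T:=-\ii\lambda^2\eta\,\fH(0)^{-1}$ is a contraction, and $\fH(\ii\tau\eta)=\fH(0)(1-\tau TB)$. Therefore
\[
 f(\ii\tau\eta)=\langle\psi,T\psi\rangle+\tau\langle T^*\psi,BT\psi\rangle+\cO(\tau^2).
\]
We have $T-1=-\fH(0)^{-1}(\fH-\ii\lambda^2Q)$, and similarly for $T^*$. Thus both $\|T\psi-\psi\|$ and $\|T^*\psi-\psi\|$ are at most
\[
 \kappa:=\frac{\|\fH\psi\|}{\lambda^2\eta}+\frac{\|Q\psi\|}\eta .
\]
It follows that $f(\ii\tau\eta)=1+\tau\langle\psi,B\psi\rangle+\cO(\tau^2+\kappa)$. On the range of $Q$ we have $|\hH_0+2s_0|\ge\delta$, so $\|Q\psi\|\le\delta^{-1}(\|\fH\psi\|+2\lambda)$. Comparing with \eqref{eq:upper} and adding \eqref{eq:high}, we arrive at
\[
 \langle\psi,\hA\psi\rangle\le C\Big(\frac\eta r\log\frac1\lambda+\tau+\frac\lambda{\delta\eta\tau}\Big)+\frac{C}{\lambda^2\eta\tau}\,\|\fH\psi\| .
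\]
The three terms in the bracket are $\lambda^{3/40}\log\frac1\lambda$, $\lambda^{1/10}$ and $\lambda^{1/5}$, while $\lambda^2\eta\tau=\lambda^{23/10}$. This proves the theorem.
\end{proof}

\section{Mixing in an energy shell: Proof of Proposition \ref{prop:shell}}

Let $\Omega:=\{n:|x(n)|\le2\}$. This set is not empty, since filling the modes one by one raises the energy in steps of at most one. Note that $w\le1/2$ everywhere and $w\gtrsim1$ on $\{|x|\le4-\theta/4\}$.

\subsection{Proof of (a)--(c)}
Suppose that $|x(n)|\le6$. Then the occupied modes have total energy at least $\theta L/2$, and so do the empty ones. Consequently,
\begin{equation}\label{eq:move}
 \text{one flip can lower, and another can raise, the energy by an amount in }[\theta/2,1].
\end{equation}
If $|x(n)|\le4+\theta/4$, a flip towards the centre leads to $|x|\le4-\theta/4$. Together with $v_k^2\ge L^{-p}$, this proves (a).

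By \eqref{eq:move}, every point of $\{|x|\le5\}$ is within $C$ flips of $\Omega$. Similarly, every point of $\Omega$ is within $C$ flips of $\{x\le-3\}$ and of $\{x\ge3\}$. A Hamming ball of bounded radius has at most $L^C$ points. Hence
\begin{equation}\label{eq:vol}
 \#\{|x|\le5\}\le L^C|\Omega|,\qquad\#\{x\le-3\}\ge L^{-C}|\Omega|,\qquad\#\{x\ge3\}\ge L^{-C}|\Omega| .
\end{equation}
Since $\mathcal Z\gtrsim|\Omega|$ and $\rho$ is $1/2$-H\"older continuous, the first bound gives (b).

For $\beta>0$ we have $\epsilon/(1+\ee^{\beta\epsilon})\le1/\beta$, so $E\ge\theta L$ forces $\beta\le1/\theta$. The case $\beta<0$ follows by exchanging occupied and empty modes. Under $\mu_\beta$, the variable $x(n)$ is a sum of independent centred variables bounded by one. Its variance satisfies $cL\le\sigma^2\le L$, because $\sum_k\epsilon_k\ge2\theta L$. By the Berry--Esseen theorem with constant $0.56$ \cite{Shevtsova}, the distribution function of $x/\sigma$ is within $0.56/\sigma$ of the standard Gaussian one. Thus
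\[
 \mu_\beta(\Omega)\ge\Big(\frac4{\sqrt{2\pi}}-1.12-o(1)\Big)\frac1\sigma\gtrsim\frac1{\sqrt L}.
\]
On $\{|x|\le4\}$ the weights $\mu_\beta(n)$ differ only by bounded factors, and so
\begin{equation}\label{eq:mulower}
 \mu_\beta(n)\gtrsim\frac1{\sqrt L\,|\Omega|}\qquad\text{if }|x(n)|\le4 .
\end{equation}
Since $\nu_E(n)\lesssim1/|\Omega|$, this proves (c).

\subsection{Proof of (d)}
The chain is a relative of the knapsack random walk, whose rapid mixing was proved by Morris and Sinclair \cite{MS}. In our situation there is a short direct argument. For $n\in\Omega$ set $D(n):=\sum_{k:\,n^k\in\Omega}|f(n^k)-f(n)|^2$. We first show that there is a number $\bar f$ with
\begin{equation}\label{eq:core}
 \sum_{n\in\Omega}|f(n)-\bar f|^2\le L^C\sum_{n\in\Omega}D(n).
\end{equation}

Let $\xi_1,\dots,\xi_L$ be independent, with $\Prob(\xi_k>b)=(1+\ee^{b\epsilon_k})^{-1}$ for $b\in\R$. The configuration $n(b):=(\bm1(\xi_k>b))_k$ has law $\mu_b$. As $b$ decreases, $n(b)$ runs through a path $\mathcal C(\xi)$ of single flips from the empty to the full configuration, with increasing energy. Let $n_*(\xi)$ be its last point with $x\le0$, so that $-1<x(n_*)\le0$. Put
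\[
 \Xi(\xi):=\sum_{n\in\mathcal C(\xi)\cap\Omega}D(n).
\]
The set $\mathcal C(\xi)\cap\Omega$ is a connected piece of the path and contains $n_*$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:along}
 |f(n)-f(n_*(\xi))|^2\le L\,\Xi(\xi)\qquad\text{for all }n\in\mathcal C(\xi)\cap\Omega .
\end{equation}

Let $\xi'$ be obtained from $\xi$ by resampling one coordinate, and choose $b$ with $n(b)=n_*(\xi)$. The point of $\mathcal C(\xi')$ at the same threshold $b$ differs from $n_*(\xi)$ by at most one flip, so it lies in $\Omega$. Applying \eqref{eq:along} to $\xi'$, we get
\[
 |f(n_*(\xi))-f(n_*(\xi'))|^2\le2\,\Xi(\xi)+2L\,\Xi(\xi').
\]
The Efron--Stein inequality \cite[Theorem 3.1]{BLM} now yields $\mathrm{Var}f(n_*)\le2L^2\,\E\,\Xi$. We choose $\bar f:=\E f(n_*)$ and apply \eqref{eq:along} to $n(\beta)$, on the event that this point lies in $\Omega$. This gives
\begin{equation}\label{eq:ES}
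 \sum_{n\in\Omega}\mu_\beta(n)|f(n)-\bar f|^2\le6L^2\,\E\,\Xi=6L^2\sum_{n\in\Omega}\Prob\big(n\in\mathcal C(\xi)\big)D(n).
\end{equation}

To bound the last probability, we integrate over the value $b$ of $\min\{\xi_k:n_k=1\}$. The density of $\xi_k$ at $b$ is at most $\Prob(\xi_k>b)$, and hence
\[
 \Prob\big(n\in\mathcal C(\xi)\big)\le L\int_\R\mu_b(n)\,\dd b .
\]
For $n\in\Omega$ and $b\ge0$, every $n'$ with $x(n')\le-3$ satisfies $\mu_b(n')\ge\ee^b\mu_b(n)$. So $\mu_b(n)\le\ee^{-b}L^C/|\Omega|$ by \eqref{eq:vol}. For $b\le0$ we use $\{x\ge3\}$ in the same way. Thus $\Prob(n\in\mathcal C(\xi))\le L^C/|\Omega|$. Inserting this and \eqref{eq:mulower} into \eqref{eq:ES} proves \eqref{eq:core}.

Finally, join each $n$ with $w(n)>0$ to $\Omega$ by at most $C$ flips towards the centre, as in \eqref{eq:move}. All points of this path except the first have $w\gtrsim1$. Hence each of its edges $\{n',n'^k\}$ satisfies $v_k^2w(n')w(n'^k)\gtrsim L^{-p}w(n)$. Each edge and each endpoint is used by at most $L^C$ paths. Therefore
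\[
 \sum_nw(n)|f(n)-\bar f|^2\le L^C\Big(\mathcal Z\,\mathcal D(f)+\sum_{n\in\Omega}|f(n)-\bar f|^2\Big).
\]
Since $\sum_{n\in\Omega}D(n)\lesssim L^p\mathcal Z\,\mathcal D(f)$, part (d) follows from \eqref{eq:core}. \qed

\section{Poisson equation: Proof of Proposition \ref{prop:poisson}}

The generator \eqref{eq:L} is of Lindblad form, with $\cL(1)=-Q\le0$. Hence $\ee^{t\cL}$ is completely positive and subunital, and so it is a contraction in operator norm. It preserves adjoints and each of the four blocks. It therefore suffices to construct the $(+,-)$ block of $Y_1$ and to add its adjoint. On this block,
\begin{equation}\label{eq:entries}
\begin{split}
 (\cL Y)(n,n')={}&\Big[\ii\vartheta(n,n')-\tfrac12(\Gamma+Q)_+(n)-\tfrac12(\Gamma+Q)_-(n')\Big]Y(n,n')\\
 &+\sum_{k:\,n_k=n_k'}\pm\,v_k^2\sqrt{w_+(n^k)\,w_-(n'^k)}\;Y(n^k,n'^k),
\end{split}
\end{equation}
where $2\vartheta(n,n')=\lambda^{-2}(x_+(n)-x_-(n'))-\Lambda_+(n)+\Lambda_-(n')$. The signs come from the anticommutation relations, and they are all positive if $n=n'$. We split the block of $B$ as $B_{\rm od}+B_{\rm d}$, according to whether $n\ne n'$ or $n=n'$. Both parts have norm $\lesssim1$.

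\subsection{Off-diagonal entries}
The moves $(n,n')\to(n^k,n'^k)$ in \eqref{eq:entries} preserve $x_+(n)-x_-(n')$, as well as the set of modes where $n$ and $n'$ differ. So $\cL$ leaves invariant the matrices supported on pairs with
\begin{equation}\label{eq:pairs}
 n\ne n',\qquad|x_+(n)-x_-(n')|\le\delta .
\end{equation}
Since $\sqrt{ab}\le(a+b)/2$, the damping in the first line of \eqref{eq:entries} exceeds the sum of the absolute values of the coefficients in the second line by at least
\[
 \gamma(n,n'):=\frac12\sum_{k:\,n_k\ne n_k'}v_k^2\big(w_+(n^k)+w_-(n'^k)\big)+\frac12\big(Q_+(n)+Q_-(n')\big).
\]

We claim that $\gamma(n,n')\ge L^{-C}$ on \eqref{eq:pairs}. This is clear unless $|x_+(n)|\le4+\delta$. In that case pick $k$ with $n_k\ne n_k'$. Flipping this mode raises the energy of one configuration and lowers that of the other. So $x_+(n^k)$ and $x_-(n'^k)$ are, in some order and up to an error $\delta$, the two numbers $x_+(n)\pm\epsilon_k$. As $L^{-p}\le\epsilon_k\le1$ and $\delta\le L^{-p}/4$, one of them has modulus at most $4-L^{-p}/2$. The corresponding value of $w$ is $\gtrsim L^{-p/2}$, which proves the claim.

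It follows that the largest entry of $\ee^{t\cL}B_{\rm od}$ is $\lesssim\ee^{-\gamma t}$, for some $\gamma\ge L^{-C}$. Combining this with the contraction property, we get
\[
 \|\ee^{t\cL}B_{\rm od}\|\lesssim\min\{1,\,2^L\ee^{-\gamma t}\}.
\]
Hence $Y_{\rm od}:=\int_0^\infty\ee^{t\cL}B_{\rm od}\,\dd t$ satisfies $\|Y_{\rm od}\|\lesssim L/\gamma$ and $\cL Y_{\rm od}=-B_{\rm od}$. The exponentially large dimension has cost only a factor $L$.

\subsection{Diagonal entries}
By \eqref{eq:adm}, $B_{\rm d}=0$ unless $|E_+-E_-|\le\delta$, which we now assume. We identify diagonal blocks with functions of $n$, so that the operator norm becomes the supremum norm. By the H\"older continuity of $m$, the differences $w_+-w_-$, $\Gamma_+-\Gamma_-$ and $\Lambda_+-\Lambda_-$ are $\cO(\delta^{1/2})$. Thus \eqref{eq:entries} gives
\begin{equation}\label{eq:classical}
 \cL f=(\ii\vartheta_0+\mathcal A)f+\cO\big(\delta^{1/2}\|f\|_\infty\big),\qquad\vartheta_0:=\frac{E_--E_+}{2\lambda^2},
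\end{equation}
where, with $\bar Q:=(Q_++Q_-)/2$,
\[
 \mathcal Af(n):=\sum_kv_k^2w_+(n^k)\big(f(n^k)-f(n)\big)-\bar Q(n)f(n).
\]

Let $f_t:=\ee^{t\mathcal A}B_{\rm d}$. Then $\|f_t\|_\infty\lesssim1$. The set $\{w_+>0\}$ is invariant under the jumps, and $\bar Q$ vanishes on it. There $\mathcal A$ is the generator of the chain in Proposition~\ref{prop:shell}. Since $B_{\rm d}$ has mean zero under $\nu_{E_+}$, part (d) gives $\|f_t\|_{L^2(\nu_{E_+})}\lesssim\ee^{-\gamma t}$ with $\gamma\ge L^{-C}$. By \eqref{eq:damp}, we may also assume that $\Gamma_++\bar Q\ge\gamma$. For every $n$ we have
\[
 \big|\partial_tf_t(n)+(\Gamma_++\bar Q)(n)f_t(n)\big|\le\sum_{n'}w_+(n')|f_t(n')|\le2^L\|f_t\|_{L^2(\nu_{E_+})}\lesssim2^L\ee^{-\gamma t}.
\]
Therefore $\|f_t\|_\infty\lesssim\min\{1,(1+2^Lt)\ee^{-\gamma t}\}$. The function $Y_{\rm d}:=\int_0^\infty\ee^{\ii\vartheta_0t}f_t\,\dd t$ thus satisfies $\|Y_{\rm d}\|\le L^C$ and $(\ii\vartheta_0+\mathcal A)Y_{\rm d}=-B_{\rm d}$. By \eqref{eq:classical}, $\|\cL Y_{\rm d}+B_{\rm d}\|\le L^C\lambda^{1/4}$.

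Taking $Y_{\rm od}+Y_{\rm d}$ as the $(+,-)$ block of $Y_1$ proves the first two bounds. The third follows from \eqref{eq:L}, because $\cL(Y_1)$ and all terms in it other than $\frac\ii2\lambda^{-2}[\hH_0,Y_1]$ have norm at most $L^C$. \qed

\section{Resolvent bound: Proof of Proposition \ref{prop:res}}

We factorise an operator close to $\fH(\zeta)$ into a creation part and an annihilation part, and then invert each of them with the help of $Y_1$.

\subsection{Preliminaries}
Define the matrix
\[
 K:=\hH_0-\lambda^2\big(\Lambda+\ii\Gamma+\ii Q+\ii\eta-\zeta B\big).
\]
By \eqref{eq:damp} and $|\zeta|\le r$,
\begin{equation}\label{eq:K}
 -\Im K\ge L^{-C}\lambda^2,\qquad\|K-\hH_0\|\lesssim\lambda^2 .
\end{equation}
Hence $G:=(K+2s_0)^{-1}$ exists, and $\|G\|\le L^C\lambda^{-2}$. By \eqref{eq:ell},
\[
 M:=\ell^*G\ell=\int(K+s)^{-1}\rho(s)\,\dd s=\ii\int_0^\infty\widehat\rho(t)\,\ee^{-\ii tK}\,\dd t .
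\]
Both $\ee^{-\ii tK}$ and $\ee^{-\ii t\hH_0}$ are contractions, so their difference is $\cO(\min\{1,t\lambda^2\})$ by Duhamel's formula. Now \eqref{eq:holder} gives
\begin{equation}\label{eq:M}
 \|M-M_0\|\lesssim\lambda .
\end{equation}

For matrices $X$ on $\widehat\cF$, define the completely positive map
\[
 \cG(X):=\lambda^2\,\ell^*G^*XG\ell=\lambda^2\int(K^*+s)^{-1}X(K+s)^{-1}\rho(s)\,\dd s .
\]
Since $K^*Y-YK=(K^*+s)Y-Y(K+s)$, every matrix $Y$ satisfies
\begin{equation}\label{eq:ward}
 \cG(K^*Y-YK)=\lambda^2(YM-M^*Y).
\end{equation}
For $Y=1$ this reads $\cG(-\Im K)=\lambda^2\Im M$. Together with \eqref{eq:K}, it implies
\begin{equation}\label{eq:Gnorm}
 \|\cG\|=\|\cG(1)\|\le L^C.
\end{equation}

The difference between $VZV$ and $\cS(Z)$ oscillates. To use this, set
\[
 \cJ(Z):=\sum_{i\ne j}\frac{V_i^*ZV_j}{\omega_j-\omega_i}.
\]
By \eqref{eq:freq}, we have $\|\cJ(Z)\|\le L^C\|Z\|$ and
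\begin{equation}\label{eq:J}
 VZV-\cS(Z)=[\hH_0,\cJ(Z)]-\cJ\big([\hH_0,Z]\big).
\end{equation}

\subsection{Factorisation}
Let $R:=\lambda GV\ell$ and $R':=\lambda\ell^*VG$. Expanding the product, we find
\begin{equation}\label{eq:fact}
\begin{split}
 \widetilde\fH:=(1+R')\,G^{-1}(1+R)&=K+2s_0+\lambda Vs_1+\lambda^2VMV\\
 &=\fH(\zeta)+\lambda^2\big(VMV-\cS(M_0)\big).
\end{split}
\end{equation}
Put $J:=\cJ(M_0)$. Since $M_0$ commutes with $\hH_0$, \eqref{eq:M} and \eqref{eq:J} give
\[
 \widetilde\fH=\fH(\zeta)+\lambda^2[\hH_0,J]+\cO(\lambda^3).
\]
The commutator is removed by a similarity transformation. Indeed, $J$ commutes with $s_0$, so $[\fH(\zeta),J]=[\hH_0,J]+\cO(L^C\lambda)$. Therefore
\begin{equation}\label{eq:sim}
 (1+\lambda^2J)^{-1}\,\fH(\zeta)\,(1+\lambda^2J)=\widetilde\fH+\cO(L^C\lambda^3).
\end{equation}

We prove below that
\begin{equation}\label{eq:Rbound}
 \|(1+R)^{-1}\|+\|(1+R')^{-1}\|\lesssim\eta^{-3/2}.
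\end{equation}
Given this, \eqref{eq:fact} yields $\|\widetilde\fH^{-1}\|\le L^C\lambda^{-2}\eta^{-3}=L^C\lambda^{-13/5}$. The error in \eqref{eq:sim} is then absorbed by a Neumann series, and the proposition follows.

\subsection{A Lyapunov function}
For a matrix $X$ on $\widehat\cF$ we have
\[
 R^*XR=V\cG(X)V=:\cT(X),
\]
which is again such a matrix. Hence $\|R^k\|^2=\|\cT^k(1)\|$. We construct a positive matrix that is strictly decreased by $\cT$.

With $Y_1$ from Proposition~\ref{prop:poisson}, set
\[
 Y:=1+(\Im\zeta)Y_1,\qquad X:=\frac{K^*Y-YK}{2\ii\lambda^2},\qquad Z:=\sqrt w\,Y\sqrt w .
\]
Then $\frac12\le Y\le2$ and $\|[\hH_0,Y]\|\le\lambda^2$. In particular, $Z\ge0$. Inserting the definition of $K$ and comparing with \eqref{eq:L}, we get the identity
\[
 X-\cS(Z)=-\cL(Y)+\eta Y+\frac1{2\ii}\big(\bar\zeta BY-\zeta YB\big).
\]
The last term equals $-(\Im\zeta)B+\cO(L^Cr^2)$. By the Poisson equation,
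\[
 -\cL(Y)=Q+(\Im\zeta)B+\cO(L^Cr\lambda^{1/4}).
\]
The terms that are linear in $B$ cancel; this is where the centring of the observable is used. By \eqref{eq:par} we are left with
\begin{equation}\label{eq:positive}
 X-\cS(Z)=Q+\eta+\cO\big(L^C(r\eta+r^2+r\lambda^{1/4})\big)\ge\frac\eta2 .
\end{equation}
Our Lyapunov function is
\begin{equation}\label{eq:Xtilde}
 \widetilde X:=X+\big(VZV-\cS(Z)\big),\qquad\text{which satisfies}\qquad VZV+\frac\eta2\le\widetilde X\le C .
\end{equation}

We claim that
\begin{equation}\label{eq:GX}
 \cG(\widetilde X)=Z+\cO(\lambda^{1/2}).
\end{equation}
For the first summand in $\widetilde X$, \eqref{eq:ward} and \eqref{eq:M} give
\[
 \cG(X)=\frac1{2\ii}(YM-M^*Y)=Yw+\frac1{2\ii}[Y,M_0^*]+\cO(\lambda).
\]
Since $\|[\ee^{-\ii t\hH_0},Y]\|\lesssim\min\{1,t\lambda^2\}$, the bound \eqref{eq:holder} shows that the commutators of $Y$ with $M_0$, $M_0^*$ and $w$ are $\cO(\lambda)$. Next, we use
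\[
 \sqrt w=\frac1\pi\int_0^\infty\frac w{w+s}\,\frac{\dd s}{\sqrt s},\qquad\Big\|\Big[\frac w{w+s},Y\Big]\Big\|\lesssim\min\Big\{1,\frac\lambda s\Big\},
\]
to obtain $\|[\sqrt w,Y]\|\lesssim\lambda^{1/2}$. Thus $\cG(X)=Z+\cO(\lambda^{1/2})$.

For the second summand, note that $\|[\hH_0,Z]\|\le\lambda^2$. By \eqref{eq:J} and \eqref{eq:K},
\[
 VZV-\cS(Z)=K^*\cJ(Z)-\cJ(Z)K+\cO(L^C\lambda^2).
\]
By \eqref{eq:ward} and \eqref{eq:Gnorm}, the image of this matrix under $\cG$ is $\cO(L^C\lambda^2)$. This proves \eqref{eq:GX}.

Since $\lambda^{1/2}\ll\eta$, it follows from \eqref{eq:Xtilde} and \eqref{eq:GX} that
\[
 \cT(\widetilde X)=VZV+\cO(\lambda^{1/2})\le\widetilde X-\frac\eta4\le(1-c\eta)\widetilde X .
\]
As $\cT$ is positive and $\eta/2\le\widetilde X\le C$, we conclude that
\[
 \|R^k\|^2=\|\cT^k(1)\|\lesssim\eta^{-1}(1-c\eta)^k .
\]
Summing the Neumann series proves \eqref{eq:Rbound} for $R$.

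Finally, $V$, $s_0$ and $\ell$ are real in the natural basis of $\widehat\cF\otimes\mathcal K$, and all terms in $K$ except $B$ are diagonal. Hence the transpose of $R'$ is the operator $R$ built from $B^{\mathrm t}=\overline B$ in place of $B$. The matrix $\overline B$ is admissible too, so \eqref{eq:Rbound} also holds for $R'$. This completes the proof of Proposition~\ref{prop:res}. \qed

\appendix

\section{Additional technical results}\label{app}

\subsection{Simplicity of the spectrum}\label{app:simple}
The discriminant of $H$ is a polynomial in the real and imaginary parts of the entries of $W_0,W_1$. It therefore suffices to find one pair for which the spectrum is simple. Take $2W_0=\mathrm{diag}(y_1,\dots,y_N)$ and $(W_1)_{ab}=s\bm1(a\ne b)$, with $s$ small.

For generic $y$, each eigenspace at $s=0$ is the tensor product of an eigenspace of $H_0$ with a basis vector $\bm e_a$. The first order perturbation vanishes on it. Since the frequencies $\omega_j$ are distinct, the second order effective Hamiltonian is diagonal in the basis $|n\rangle$, with entries
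\[
 -\lambda^2s^2\sum_{b\ne a}\sum_k\frac{v_k^2}{(1-2n_k)\epsilon_k+y_b-y_a}.
\]
For different $n$ these rational functions of $y$ have different poles. So for generic $y$ their values are distinct, and the spectrum is simple for small $s\ne0$. \qed

\subsection{Proof of Corollary \ref{cor:FD}}
By a union bound, with the stated probability \eqref{eq:main} holds for all Pauli strings $A$. We may assume $\lambda^{1/20}\le1/L$. It remains to compare $\nu_E(h)$ with $\mu_{\beta(E)}(h)$, where $h(n):=\langle n|A|n\rangle$ and $A$ is a Pauli string supported in $X$.

If $A$ changes the parity of the particle number, then $h=0$. Otherwise $A$ is a polynomial in the operators $a_y,a_y^*$ with $y\in X$. By Wick's rule, $h$ is then a polynomial, with degree and coefficients bounded in terms of $q$, in the bounded quantities
\[
 \langle n|a_y^*a_{y'}|n\rangle=\sum_k\phi_k(y)\phi_k(y')\,n_k,\qquad y,y'\in X .
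\]
Since $|\phi_k(y)|^2\le2/L$, one flip changes $h$ by at most $C_q/L$. The bounded differences inequality \cite[Theorem 6.2]{BLM} and Proposition~\ref{prop:shell}(c) give
\[
 \nu_E\big(|h-\mu_\beta(h)|>s\big)\lesssim\sqrt L\,\ee^{-c_qLs^2}.
\]
Taking $s$ to be a large multiple of $\sqrt{\log L/L}$ and summing over the $4^q$ Pauli strings in $X$ proves the corollary. \qed

\subsection{Proof of Corollary \ref{cor:time}}
Let $g\ge0$ be a Schwartz function of integral one whose Fourier transform is supported in $[-1,1]$. Define
\[
 A_g:=\int\lambda^4g(\lambda^4t)\,\ee^{\ii tH}A\ee^{-\ii tH}\,\dd t .
\]
The time averages of $A$ and $A_g$ over $[0,T]$ differ by $\cO(\lambda^{-4}/T)=\cO(\lambda)$.

Divide $I$ into the smallest possible number of equal intervals of length at most $\lambda^4$. Let $e_a$ be their midpoints and $P_a$ the corresponding spectral projections of $H$. Theorem~\ref{thm:quasi} gives
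\[
 \|P_a(A-\langle A\rangle_{e_a})P_b\|\le\lambda^{1/16}.
\]
The same bound holds with $A_g$ in place of $A$, and $P_aA_gP_b=0$ for $|a-b|>3$. Summing the seven remaining block diagonals, we obtain
\[
 \Big\|\bm1_I(H)\,A_g\,\bm1_I(H)-\sum_a\langle A\rangle_{e_a}P_a\Big\|\le7\lambda^{1/16}.
\]
This bound is preserved by time averaging. By Proposition~\ref{prop:shell}(b), $\langle A\rangle_E$ varies by at most $\lambda$ on each interval, and the corollary follows. \qed

\begin{thebibliography}{99}

\bibitem{BKL} G.~Biroli, C.~Kollath, A.~M.~L\"auchli. Effect of rare fluctuations on the thermalization of isolated quantum systems. \emph{Phys. Rev. Lett.} \textbf{105}, 250401 (2010).

\bibitem{BLS} C.~Bordenave, C.~Letrouit, M.~Sabri. Quantum mixing on large Schreier graphs. Preprint (2026).

\bibitem{BLM} S.~Boucheron, G.~Lugosi, P.~Massart. \emph{Concentration Inequalities}. Oxford University Press (2013).

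\bibitem{Brenes} M.~Brenes, T.~LeBlond, J.~Goold, M.~Rigol. Eigenstate thermalization in a locally perturbed integrable system. \emph{Phys. Rev. Lett.} \textbf{125}, 070605 (2020).

\bibitem{CB} C.-F.~Chen, F.~G.~S.~L.~Brand\~ao. Fast thermalization from the eigenstate thermalization hypothesis. arXiv:2112.07646.

\bibitem{CGV} C.-F.~Chen, J.~Garza-Vargas, R.~van Handel. A new approach to strong convergence II. The classical ensembles. arXiv:2412.00593.

\bibitem{CEH} G.~Cipolloni, L.~Erd\H os, J.~Henheik. Eigenstate thermalisation at the edge for Wigner matrices. arXiv:2309.05488.

\bibitem{CEH2} G.~Cipolloni, L.~Erd\H os, J.~Henheik. On a Rosenzweig--Porter-type model. arXiv:2607.02446.

\bibitem{CES} G.~Cipolloni, L.~Erd\H os, D.~Schr\"oder. Eigenstate thermalization hypothesis for Wigner matrices. \emph{Commun. Math. Phys.} \textbf{388}, 1005--1048 (2021).

\bibitem{Davies} E.~B.~Davies. Markovian master equations. \emph{Commun. Math. Phys.} \textbf{39}, 91--110 (1974).

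\bibitem{DRH} W.~De Roeck, F.~Huveneers. Stability and instability towards delocalization in many-body localization systems. \emph{Phys. Rev. B} \textbf{95}, 155129 (2017).

\bibitem{Deutsch} J.~M.~Deutsch. Quantum statistical mechanics in a closed system. \emph{Phys. Rev. A} \textbf{43}, 2046--2049 (1991).

\bibitem{EHR} L.~Erd\H os, J.~Henheik, V.~Riabov. Anomalous rate of eigenstate thermalisation at singularities of the density of states. arXiv:2607.03546.

\bibitem{HT} U.~Haagerup, S.~Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.} \textbf{162}, 711--775 (2005).

\bibitem{Huveneers} F.~Huveneers. Many-body localization: an introduction for mathematicians. arXiv:2609.39462.

\bibitem{LP} J.~L.~Lebowitz, L.~Pastur. A random matrix model of relaxation. \emph{J. Phys. A} \textbf{37}, 1517--1534 (2004).

\bibitem{Lehner} F.~Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} \textbf{121}, 453--486 (1999).

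\bibitem{Meckes} E.~S.~Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press (2019).

\bibitem{Mori} T.~Mori. Weak eigenstate thermalization with large deviation bound. arXiv:1609.09776.

\bibitem{MS} B.~Morris, A.~Sinclair. Random walks on truncated cubes and sampling 0-1 knapsack solutions. \emph{SIAM J. Comput.} \textbf{34}, 195--226 (2004).

\bibitem{Planck} M.~Planck. \emph{The Theory of Heat Radiation}. Blakiston, Philadelphia (1914).

\bibitem{Roos} B.~Roos, S.~Sugimoto, S.~Teufel, R.~Tumulka, C.~Vogel. Macroscopic thermalization for highly degenerate Hamiltonians after slight perturbation. arXiv:2408.15832.

\bibitem{Santos} L.~F.~Santos. Integrability of a disordered Heisenberg spin-1/2 chain. \emph{J. Phys. A} \textbf{37}, 4723--4729 (2004).

\bibitem{Shevtsova} I.~G.~Shevtsova. An improvement of convergence rate estimates in the Lyapunov theorem. \emph{Dokl. Math.} \textbf{82}, 862--864 (2010).

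\bibitem{Srednicki} M.~Srednicki. Chaos and quantum thermalization. \emph{Phys. Rev. E} \textbf{50}, 888--901 (1994).

\bibitem{SHRE} S.~Sugimoto, J.~Henheik, V.~Riabov, L.~Erd\H os. Eigenstate thermalisation hypothesis for translation invariant spin systems. \emph{J. Stat. Phys.} \textbf{190}, 128 (2023).

\bibitem{SBT} D.~Sutter, M.~Berta, M.~Tomamichel. Multivariate trace inequalities. \emph{Commun. Math. Phys.} \textbf{352}, 37--58 (2017).

\bibitem{Tsuji} N.~Tsuji. Strong eigenstate thermalization in Singer-cycle Clifford circuits. arXiv:2611.22391.

\end{thebibliography}

\end{document}
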